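\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\conc}{\operatorname{conc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\pf}{\noindent{\it Proof.} }
\def\endpf{\hfill $\Box$ \vskip0.4cm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Intervals in the subset sums of self-similar Markov sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}
The points of a discrete self-similar Markov set form a multiplicative random walk. We show that, for absolutely continuous steps, the sums of subsets of these points fill intervals if the mean logarithmic spacing is less than $\log 2$, and form a null set otherwise. In the first case the associated random Bernoulli convolution has a H\"older continuous density. More generally, we find the exact conditions for a continuous density and for interior points in the Peres--Simon--Solomyak model of iterated function systems with multiplicative errors. For Arratia's random set, derived from the scale-invariant Poisson process, the threshold is $\theta=1/\log 2$. Above the same threshold, the sizes of invariant sets of a Ewens permutation of $n$ points include a run of order $n$ consecutive integers.

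\section{Introduction}

The {\em set of subset sums} of a finite or summable sequence $x=(x_1,x_2,\ldots)$ of positive numbers is
$$\Sigma(x)=\Big\{\sum_k\epsilon_kx_k:\ \epsilon_k\in\{0,1\}\Big\}.$$
For instance $\Sigma(1,2,5)=\{0,1,2,3,5,6,7,8\}$, while $x_k=2^{-k}$ gives $[0,1]$ and $x_k=3^{-k}$ gives a Cantor set. Choosing the $\epsilon_k$ by fair coin tosses puts a probability measure on $\Sigma(x)$, the {\em Bernoulli convolution} of $x$. If this measure has a continuous density, then $\Sigma(x)$ contains an interval. We ask when this happens for random $x$.

A random set $S\subset\RR_+$ is {\em self-similar} if its law is invariant under dilations. Gnedin and Pitman \cite{GP} studied such sets through the stationary set $-\log S$. They showed that the Markov property of the associated random compositions corresponds to regeneration of this stationary set, and accordingly we call $S$ {\em self-similar Markov} in that case. We consider the discrete case, where $-\log S$ is a stationary renewal process. The points $x_1>x_2>\cdots$ of $S$ below a given level then have independent, identically distributed (i.i.d.) ratios.

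Subset sums of such sequences belong to a model introduced by Peres, Simon and Solomyak \cite{PSS}. Fix $\ell\ge2$, real {\em digits} $d_1,\ldots,d_\ell$, positive {\em ratios} $r_1,\ldots,r_\ell$, and positive probabilities $p_1,\ldots,p_\ell$ with sum $1$ and $\sum p_i\log r_i<0$. We assume that either the digits are distinct, or the digits have a common nonzero value and the ratios are distinct. The {\em errors} $Y_1,Y_2,\ldots$ are i.i.d.\ positive random variables with an absolutely continuous law and
$$\EE|\log Y_1|<\infty,\qquad \EE\log Y_1=0.$$
The last condition is a normalisation, since a constant factor can be moved into the ratios. The {\em letters} $I_1,I_2,\ldots$ are i.i.d.\ with law $(p_i)$, independent of the errors. By the law of large numbers the series
\begin{equation}\label{series}
\Xi=\sum_{k\ge1}d_{I_k}\prod_{l<k}r_{I_l}Y_l
\end{equation}
converges absolutely almost surely (a.s.). Let $\mu$ be the conditional law of $\Xi$ given the errors. If all $r_i<1$, the series converges uniformly over all sequences of letters, and its values form a random compact set $K$, the {\em attractor}.

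\begin{theorem}\label{pss}
{\rm \cite{PSS}} Under a boundedness condition on the density of $Y_1$, the measure $\mu$ is a.s.\ absolutely continuous if $\sum p_i\log(p_i/r_i)<0$, and a.s.\ singular if this sum is positive.
\end{theorem}

In particular $K$ has positive Lebesgue measure when $\sum r_i>1$. This left open the question whether $K$ contains intervals throughout the same range, and the question of when the density of $\mu$ is continuous. We answer both, with no condition on the density of $Y_1$. Continuity is decided by the maximum of $\log(p_i/r_i)$ in place of its mean.

\begin{theorem}\label{main}
\begin{itemize}
\item[\rm(i)] If $p_i<r_i$ for all $i$, then $\mu$ a.s.\ has a bounded density which is H\"older continuous on $\RR$, with a nonrandom exponent.
\item[\rm(ii)] Otherwise, $\mu$ a.s.\ has no locally bounded density.
\end{itemize}
\end{theorem}

\begin{theorem}\label{sets}
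Suppose all $r_i<1$. If $\sum r_i>1$, then a.s.\ $K$ is the closure of its interior and its boundary is Lebesgue null. If $\sum r_i\le1$, then $K$ is a.s.\ Lebesgue null.
\end{theorem}

\noindent{\bf Example 1} \cite{PSS,BKTZ}
Let $\lambda_k$ be i.i.d., positive and absolutely continuous, with $\EE\log\lambda_1=-m\in(-\infty,0)$. Take digits $0,1$, probabilities $1/2$, ratios $e^{-m}$, and $Y_k=e^m\lambda_k$. Then $K$ is the set of subset sums of $(1,\lambda_1,\lambda_1\lambda_2,\ldots)$, and $\mu$ is its {\em random Bernoulli convolution}. For $\lambda_1$ uniform on an interval, Baker, Koivusalo, Troscheit and Zhang \cite{BKTZ} proved that the Fourier transform of $\mu$ is integrable when $e^{-m}>2/\pi$, improving a bound in \cite{PSS}. As far as we know, this was the widest range in which interior points had been found. Theorems \ref{main} and \ref{sets} give a continuous density and interior points exactly when $e^{-m}>1/2$.

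\vskip0.3cm
\noindent{\bf Example 2} \cite{arratia,PSS}
The Poisson process $S$ with intensity $\theta\,dx/x$ is self-similar Markov, with $m=1/\theta$. Arratia \cite{arratia} asked about the size of its set of subset sums, and it was shown in \cite{PSS} that this set has positive measure for $\theta>1/\log2$. Splitting $S$ into two independent halves and applying Steinhaus's theorem yields intervals for $\theta>2/\log2$. Theorem \ref{sets} yields them for all $\theta>1/\log2$.

\vskip0.3cm
\noindent{\bf Example 3} \cite{PSS}
In the perturbed form of a system proposed by Sinai, both digits are $1$, the ratios are $1\pm a$ with $0<a<1$, and the probabilities are $1/2$. Theorem \ref{pss} gives absolute continuity for $a<\sqrt3/2$. By Theorem \ref{main}, there is a continuous density if and only if $a<1/2$.

\vskip0.3cm
Under the correspondence of \cite{GP}, the combinatorial counterpart of Example 2 is the Ewens composition ${\cal C}_n$ of $n$. Its parts are distributed as the cycle lengths of a permutation of $n$ points chosen with probability proportional to $\theta^{\#\,\rm cycles}$. So $\Sigma({\cal C}_n)$ is the set of sizes of invariant sets of this permutation. Let $\Lambda_n$ be the length of the longest run of consecutive integers in $\Sigma({\cal C}_n)$.

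\begin{theorem}\label{ewens}
If $\theta>1/\log2$, then $\lim_{c\downarrow0}\liminf_{n}\PP(\Lambda_n\ge cn)=1$. If $\theta\le1/\log2$, then $\Lambda_n/n\to0$ in probability.
\end{theorem}

The constant $1/\log2$ also appears in \cite{BFJL}, which concerns the density of sets of subset sums and their intersections. Interior points and continuous densities have been obtained in \cite{DSSS,BR} for systems with a separate independent error for every finite word. In (\ref{series}) all words of a given length share one error, so that kind of spatial independence is not available.

On the logarithmic scale the errors are the steps of a random walk, which resembles the regenerative sets of \cite{GP}. If the walk of errors is pinned at regularly spaced epochs, the band of scales between two pins can still be dilated, independently of the other bands. This represents $\mu$ as an average of convolutions with independently dilated factors. For such convolutions we estimate a high even moment, which retains the cancellation between frequencies that is lost in bounds on $|\hat\mu|$.

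Several ingredients are borrowed. The splitting of a convolution into a dense part and a sparse smoothing part is used by Shmerkin \cite{shmerkin}, and conditioning on the types of blocks comes from \cite{GSSY}. Odlyzko's lemma \cite{odlyzko} and the Littlewood--Offord inequality are familiar companions in the study of random matrices \cite{KKS}. Increasing chains of subspaces govern equal subset sums in \cite{FGK}.

\section{Convolutions with independent dilations}

\subsection{Some definitions}

For a probability measure $\nu$ on $\RR$, let $\hat\nu(\xi)=\int e^{i\xi x}\nu(dx)$. Let $\conc(\nu,\delta)$ be the supremum of the masses of closed intervals of length $\delta$. Fix a smooth even function $0\le\chi\le1$, supported in $1/2\le|\xi|\le2$, with $\sum_{k\in\ZZ}\chi(2^{-k}\xi)=1$ for $\xi\ne0$. Let $\Delta_R\nu$ be the real function with Fourier transform $\chi(\xi/R)\hat\nu(\xi)$. By Young's inequality, for any probability measure $\nu'$,
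\begin{equation}\label{young}
\|\Delta_R(\nu*\nu')\|_q\le\|\Delta_R\nu\|_q .
\end{equation}
Suppose that for some $q\ge2$
\begin{equation}\label{crit}
\|\Delta_R\nu\|_q=O(R^{-2/q})\qquad(R=1,2,4,\ldots).
\end{equation}
Bernstein's inequalities then give $\|\Delta_R\nu\|_\infty=O(R^{-1/q})$ and $\|(\Delta_R\nu)'\|_\infty=O(R^{1-1/q})$. Now $\nu$ is the sum of these pieces and of a bounded function with bounded derivative. So (\ref{crit}) implies that $\nu$ has a bounded density which is H\"older continuous with exponent $1/q$.

\subsection{Two bounds on concentration}

The first bound is the Kolmogorov--Rogozin form of the Littlewood--Offord inequality.

\begin{lemma}\label{LO}
{\rm \cite{rogozin}} There is an absolute constant $C_0\ge1$ such that, if $\conc(\nu_l,\delta)\le1/2$ for $l=1,\ldots,q$, then $\conc(\nu_1*\cdots*\nu_q,\delta)\le C_0/\sqrt q$.
\end{lemma}

The second is a quantitative form of Odlyzko's lemma.

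\begin{lemma}\label{odl}
Let $\sigma\in\RR^q$ have independent coordinates with law $\nu$, and put $\delta'=2^{-q/2-1}\delta$. For every subspace $V$ of codimension $c$,
$$\PP(\dist(\sigma,V)\le\delta')\le\conc(\nu,\delta)^c.$$
\end{lemma}
\pf Assume $c\ge1$. Let $U$ be a $c\times q$ matrix whose rows are an orthonormal basis of $V^\perp$, so that $\dist(\sigma,V)=|U\sigma|$. By the Cauchy--Binet formula, the squares of the $c\times c$ minors of $U$ sum to $1$. Hence some set $I$ of $c$ columns has $|\det U_I|\ge2^{-q/2}$. The singular values of $U_I$ are at most $1$, so each is at least $2^{-q/2}$. Given the coordinates outside $I$, the condition $|U\sigma|\le\delta'$ therefore confines $\sigma_I$ to a set of diameter at most $\delta$. Such a set lies in a cube of side $\delta$.
\endpf

\subsection{The moment bound}

Let $T_1,\ldots,T_n,D_1,\ldots,D_n$ be independent real random variables, where $D_j$ has law $\nu_j$. For given $\rho_j>0$, let $\zeta$ be the conditional law of $\sum_j\rho_jT_jD_j$ given $(T_j)$.

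\begin{proposition}\label{moment}
Fix an even $q\ge2$, numbers $\delta>0$ and $0<s\le1$, and a function $\omega$ tending to $0$ at infinity. There are constants $A,C$, depending only on these data, with the following property. Let $R\ge1$, and let $J_1,J_2$ be disjoint subsets of $\{1,\ldots,n\}$ such that
\begin{itemize}
\item $|\EE e^{itT_j}|\le\omega(|t|)$ for all $t$ and $j\in J_1\cup J_2$;
\item $\conc(\nu_j,\delta)\le s_j$ for $j\in J_1$, where $s\le s_j\le1$;
\item $\conc(\nu_j,\delta)\le1/2$ and $\rho_jR\ge A$ for $j\in J_2$.
\end{itemize}
Put $\Pi_k=\prod_{j\in J_1,\,j<k}s_j$, and let $W$ be the largest of $R\,\Pi_{n+1}$ and the numbers $\Pi_k/\rho_k$, $k\in J_1$. Then
\begin{equation}\label{mom}
\EE\|\Delta_R\zeta\|_q^q\le C\,(n+1)^q\,4^n\,(2C_0/\sqrt q)^{|J_2|}\,W^{q-1}.
\end{equation}
\end{proposition}
\pf Let $\HH\subset\RR^q$ be the hyperplane orthogonal to ${\bf 1}=(1,\ldots,1)$. Since $q$ is even, $\|\Delta_R\zeta\|_q^q$ is a constant multiple of
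$$\int_\HH\prod_{l=1}^q\chi(\xi_l/R)\hat\zeta(\xi_l)\,d\xi.$$
Let $\varphi_j$ be the characteristic function of $T_j$, and let $\sigma_j$ be independent vectors with laws $\nu_j^{\otimes q}$. Then
\begin{equation}\label{product}
\EE\prod_{l=1}^q\hat\zeta(\xi_l)=\prod_{j=1}^n\EE\,\varphi_j(\rho_j\langle\sigma_j,\xi\rangle).
\end{equation}
Put $\eta=\min(s^q,q^{-1/2})$, choose $t_0>0$ with $\omega(t)\le\eta$ for $t>t_0$, and set $A=4t_0/\delta$. Every factor in (\ref{product}) has modulus at most $1$. For $j\in J_1\cup J_2$ the modulus is also at most
\begin{equation}\label{slab}
\PP(|\langle\sigma_j,\xi\rangle|\le t_0/\rho_j)+\eta.
\end{equation}
We need only consider $\xi$ with $R/2\le|\xi_l|\le2R$ for all $l$.

Let $j\in J_2$. Each summand of $\langle\sigma_j,\xi\rangle$ has concentration at most $1/2$ on intervals of length $\delta R/2$, and $\delta R/2\ge2t_0/\rho_j$. By Lemma \ref{LO}, (\ref{slab}) is at most $2C_0/\sqrt q$.

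For $j\in J_1$, obtain $\sigma'_j$ from $\sigma_j$ by independently replacing it with the zero vector with probability $\eta/(1+\eta)$. Then (\ref{slab}) equals $(1+\eta)\,\PP(|\langle\sigma'_j,\xi\rangle|\le t_0/\rho_j)$. By Fubini's theorem, the integral of the product of these bounds is at most $2^n\,\EE\,{\rm vol}(\Omega)$, where
$$\Omega=\{\xi\in\HH:\ |\xi|\le2R\sqrt q,\ \ |\langle\sigma'_j,\xi\rangle|\le t_0/\rho_j\ \mbox{ for all }j\in J_1\}.$$

To estimate this volume, start with $V=\RR{\bf 1}$ and scan $J_1$ in increasing order. {\em Accept} $j$ if $\dist(\sigma'_j,V)>\delta'$, and in that case enlarge $V$ by adjoining $\sigma'_j$. Let $k_1<\cdots<k_h$ be the accepted indices, so $h\le q-1$. The Gram--Schmidt process gives an orthonormal basis $u_1,\ldots,u_{q-1}$ of $\HH$ such that, for $l\le h$, the vector $\sigma'_{k_l}$ lies in the span of ${\bf 1},u_1,\ldots,u_l$ and $|\langle\sigma'_{k_l},u_l\rangle|>\delta'$. Given the first $l-1$ coordinates of $\xi\in\Omega$ in this basis, the $l$th lies in an interval of length $2t_0/(\delta'\rho_{k_l})$. Hence
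\begin{equation}\label{vol}
{\rm vol}(\Omega)\le C\,R^{q-1-h}\prod_{l=1}^h\rho_{k_l}^{-1}.
\end{equation}

Now prescribe $k_1,\ldots,k_h$. When $j$ is examined, $V$ has codimension $c_j=q-1-\#\{l:k_l<j\}$. By Lemma \ref{odl}, the conditional probability of rejecting $j$ is at most $s_j^{c_j}+\eta\le2s_j^{c_j}$. The conditional probability of accepting it is at most $1\le s^{-q}s_j^{c_j}$. So the prescribed indices are the accepted ones with probability at most
\begin{equation}\label{traj}
s^{-q^2}2^n\prod_{j\in J_1}s_j^{c_j}\le s^{-q^2}2^n\,\Pi_{n+1}^{q-1-h}\prod_{l=1}^h\Pi_{k_l}.
\end{equation}
The product of the right sides of (\ref{vol}) and (\ref{traj}) is at most $C2^nW^{q-1}$. There are at most $(n+1)^q$ choices of accepted indices, and (\ref{mom}) follows.
\endpf

\noindent{\bf Remark.} We will keep $W$ bounded and take $|J_2|$ to be a small fixed fraction of $n$. The gain in (\ref{mom}) is then a power of $R$ whose exponent grows like $\log q$. Passing from $\|\cdot\|_q^q$ to $\|\cdot\|_\infty^q$ costs only one factor of $R$, whatever the value of $q$.

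\section{Regeneration, blocks and types}

Until the proof of Theorem \ref{main}(ii), assume that $\beta:=\max_ip_i/r_i<1$.

\subsection{Types}

Choose $L\ge2$ with $\ell(L+1)^\ell\beta^{L+1}\le e^{-1}$. Cut the sequences of letters and errors into consecutive blocks of length $L+1$, and write the $j$th block as $I_{j,0},\ldots,I_{j,L}$ and $Y_{j,0},\ldots,Y_{j,L}$. The {\em type} $\tau_j$ of this block records $I_{j,0}$ and the multiset $\{I_{j,1},\ldots,I_{j,L}\}$.

Let $N(\tau)$ be the number of strings of type $\tau$. Let $p(\tau)$ and $r(\tau)$ be the products of the probabilities and of the ratios along any such string. There are at most $\ell(L+1)^\ell$ types, and $\tau$ has probability $N(\tau)p(\tau)$. Therefore
\begin{equation}\label{typesum}
\EE\frac1{N(\tau_1)r(\tau_1)}=\sum_\tau\frac{p(\tau)}{r(\tau)}\le e^{-1}.
\end{equation}
We also put $\kappa=\EE[1/N(\tau_1)]<1$ and $B=\max\{1,\EE[1/r(\tau_1)]\}$.

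\subsection{Pinning the errors}

Let $\GG$ be the $\sigma$-field generated by the i.i.d.\ vectors
$$(Y_{j,1},\ldots,Y_{j,L-1},\ Y_{j,0}Y_{j,L}),\qquad j\ge1.$$
The block products $Z_j=Y_{j,0}\cdots Y_{j,L}$ are $\GG$-measurable. Given $\GG$, the variables $T_j=Y_{j,0}$ are independent. Their conditional laws are absolutely continuous, because $(Y_{j,0},Y_{j,0}Y_{j,L})$ has a joint density. Define
$$\rho_j=r_{I_{j,0}}\prod_{i<j}r(\tau_i)Z_i,\qquad
D_j=\sum_{k=1}^Ld_{I_{j,k}}\prod_{1\le l<k}r_{I_{j,l}}Y_{j,l}.$$
Grouping the terms of (\ref{series}) gives
\begin{equation}\label{grouped}
\Xi=\Xi_0+\sum_{j\ge1}\rho_jT_jD_j,
\end{equation}
where $\Xi_0$ and the $\rho_j$ are determined by $\GG$ and the types. Given $\GG$ and the types, the $T_j$ and $D_j$ are all independent. The string defining $D_j$ is then uniform over the $N(\tau_j)$ possibilities.

For given $\delta$ and $\omega$, call block $j$ {\em good} if different strings of the same type always give values of $D_j$ more than $\delta$ apart, and $|\EE(e^{itT_j}\mid\GG)|\le\omega(|t|)$ for all $t$. These events are $\GG$-measurable and i.i.d.

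\begin{lemma}\label{good}
For every $\varepsilon>0$ there are $\delta>0$ and a function $\omega$ tending to $0$ at infinity such that a block is good with probability at least $1-\varepsilon$.
\end{lemma}
\pf Take two strings of the same type which first differ in place $k\ge1$. The difference of their values of $D_j$ is a polynomial in $Y_{j,1},\ldots,Y_{j,L-1}$. If the digits are distinct, the coefficient of $Y_{j,1}\cdots Y_{j,k-1}$ is nonzero. If the digits are equal, the ratios are distinct. Since the multisets agree we have $k<L$, and the coefficient of $Y_{j,1}\cdots Y_{j,k}$ is nonzero. In either case the difference is a.s.\ nonzero. There are finitely many pairs of strings, so a suitable $\delta$ exists. The existence of $\omega$ follows from the Riemann--Lebesgue lemma and Egorov's theorem.
\endpf

Choose an integer $M$ and $\varepsilon>0$ with
\begin{equation}\label{sparse}
(\varepsilon+1/M)(1+\log B)\le1/4,
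\end{equation}
and fix $\delta,\omega$ as in the lemma. Call a good block {\em reserved} if its index is a multiple of $M$, and {\em active} otherwise.

\subsection{Proof of Theorem \ref{main}}

{\it Part} (i). Condition on $\GG$. By the law of large numbers we may assume that $\log(Z_1\cdots Z_k)=o(k)$, that active blocks have frequency at least $1-\varepsilon-1/M$, and that reserved blocks have frequency at least $3/(4M)$. Constants $C$, and the meaning of `large $R$', may depend on $\GG$ and $q$, but not on the types. We write $\EE_\tau$ for the average over the types.

Put $r_*=\min r_i<1$ and
$$m_0=1+(L+1)\log(1/r_*),\qquad b=\frac1{2m_0},\qquad a=\max\Big\{1,\frac2{\log(1/\kappa)}\Big\}.$$
For large $R$ let $n=\lceil a\log R\rceil$. Let $J_1$ be the set of active $j\le n$, and $F$ the set of reserved $j\le b\log R$. Then
$$|J_1|\ge n/2,\qquad |F|\ge\frac{b\log R}{2M}.$$
For every sequence of types we have $\rho_j\ge C^{-1}e^{-m_0j}$, hence $\rho_jR\ge C^{-1}\sqrt R$ for $j\in F$.

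Given the types, let $\zeta_\tau$ be the law of $\sum_{j\le n}\rho_jT_jD_j$ conditional on the errors. Proposition \ref{moment} applies to $\zeta_\tau$ with
$$J_2=\{j\in F:N(\tau_j)\ge2\},\qquad s_j=1/N(\tau_j),\qquad s=1/L!\,.$$
By (\ref{grouped}), $\mu$ is the average over types of measures having $\zeta_\tau$ as a convolution factor. Take $q$ even and so large that $u:=(2C_0/\sqrt q)^{1/q}<1$. Using (\ref{young}), Minkowski's inequality, (\ref{mom}) and $W^{1-1/q}\le1+W$, we obtain
\begin{equation}\label{mink}
\EE\big(\|\Delta_R\mu\|_q^q\mid\GG\big)^{1/q}\le C(n+1)\,4^{n/q}\,
\EE_\tau\Big[u^{|J_2|}\Big(1+R\,\Pi_{n+1}+\sum_{k\le n}\frac{\Pi_k}{\rho_k}\Big)\Big].
\end{equation}

Each term on the right factorises over the blocks. Let $\gamma>0$ be the smaller of the two probabilities of $\{N(\tau_1)\ge2\}$, one under the law of $\tau_1$ and one under that law biased by $1/r(\tau_1)$. Put $v=1-\gamma(1-u)$. Then
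$$\EE\,u^{1(N(\tau_1)\ge2)}\le v,\qquad \EE\big[u^{1(N(\tau_1)\ge2)}/r(\tau_1)\big]\le vB.$$
Since $F$ and $J_1$ are disjoint,
$$\EE_\tau u^{|J_2|}\le v^{|F|},\qquad
\EE_\tau\big[u^{|J_2|}R\,\Pi_{n+1}\big]\le v^{|F|}R\,\kappa^{n/2}\le v^{|F|}.$$
Let $a_k$ be the number of active blocks before block $k$. By (\ref{typesum}) and (\ref{sparse}),
$$\EE_\tau\Big[u^{|J_2|}\frac{\Pi_k}{\rho_k}\Big]\le
v^{|F|}\,\frac{e^{-a_k}B^{k-1-a_k}}{r_*Z_1\cdots Z_{k-1}}\le C\,v^{|F|}e^{-k/2}.$$
So the right side of (\ref{mink}) is at most
$$C\,(\log R)\,\exp\Big\{\Big(\frac{a\log4}q-\frac{\gamma b(1-u)}{2M}\Big)\log R\Big\}.$$

The constants $a,b,\gamma,M$ are nonrandom and do not depend on $q$, whereas $q(1-u)\sim\frac12\log q$ as $q\to\infty$. We can therefore fix a nonrandom even $q$ with
$$\frac{\gamma b\,q(1-u)}{2M}\ge a\log4+4.$$
Then $\EE(\|\Delta_R\mu\|_q^q\mid\GG)\le CR^{-3}$ for large $R$. It follows that the sum of $R^2\|\Delta_R\mu\|_q^q$ over $R=1,2,4,\ldots$ is a.s.\ finite. Thus $\mu$ satisfies (\ref{crit}), which proves (i).

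\vskip0.2cm
\noindent{\it Part} (ii). Put $X_n=Y_1\cdots Y_n$, and let $\mu^{(n)}$ be the measure built from $Y_{n+1},Y_{n+2},\ldots$. The walk $\log X_n$ is centred and nondegenerate, so the stopping times
\begin{equation}\label{stop}
n_k=\min\{n\ge1:X_n\le1/k\}
\end{equation}
are a.s.\ finite. They tend to infinity, and each $\mu^{(n_k)}$ has the same distribution as $\mu$.

Suppose $p_i\ge r_i$, so that $r_i<1$. Taking the first $n$ letters equal to $i$ shows that $\mu$ dominates $p_i^n$ times the image of $\mu^{(n)}$ under a map $x\mapsto y_n+r_i^nX_nx$. Here $y_n$ converges and $r_i^nX_n\to0$. For $t>0$, let $E_k$ be the image of $[-t,t]$ under the map with $n=n_k$. These intervals shrink to a point, and
$$\frac{\mu(E_k)}{\Leb(E_k)}\ge\frac{k}{2t}\,\mu^{(n_k)}[-t,t].$$
With probability at least $\PP(\mu[-t,t]\ge1/2)$, we have $\mu^{(n_k)}[-t,t]\ge1/2$ for infinitely many $k$. On that event $\mu$ has no locally bounded density. Now let $t\to\infty$.
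\endpf

\section{The attractor}

\subsection{Proof of Theorem \ref{sets}}

Let $K^{(n)}$ be the attractor built from $Y_{n+1},Y_{n+2},\ldots$. For each $n$, the set $K$ is a union of translates of the sets $r_{i_1}\cdots r_{i_n}X_nK^{(n)}$, one for each word $i_1\ldots i_n$. The diameters of these copies tend to $0$ uniformly.

If $\sum r_i\le1$, the stopping times (\ref{stop}) give $\Leb(K)\le\Leb(K^{(n_k)})/k$. So for $x>0$ we have $\PP(\Leb(K)>x)\le\PP(\Leb(K)>kx)$, which tends to $0$ as $k\to\infty$.

If $\sum r_i>1$, apply Theorem \ref{main} with $p_i=r_i/\sum_jr_j<r_i$. Then $K$ carries a probability measure with a continuous density, so it contains an interval. By the ergodic theorem there is $c>0$ such that a.s., for infinitely many $n$, the set $K^{(n)}$ contains an open interval of length $c\,{\rm diam}\,K^{(n)}$. Hence for every $x\in K$ there are arbitrarily small $t>0$ such that $[x-t,x+t]$ contains an open interval of length $ct$ lying in $K$. This shows that $x$ is in the closure of the interior of $K$, and that $x$ is not a density point of $\partial K$. By Lebesgue's density theorem $\partial K$ is null.
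\endpf

\subsection{Self-similar Markov sets}

For a discrete self-similar Markov set $S$, let $\Sigma(S)$ be the set of all finite values of sums over subsets of $S$. This is again a self-similar set. In the terminology of \cite{GP} it is {\em heavy} if it has positive Lebesgue measure with positive probability.

\begin{corollary}\label{markov}
Let the spacings of the stationary renewal process $-\log S$ be absolutely continuous with mean $m$. If $m<\log2$, then $\Sigma(S)$ is a.s.\ the closure of its interior, and
$$\PP(1\in{\rm int}\,\Sigma(S))=\PP(1\in\Sigma(S))>0.$$
If $m\ge\log2$, then $\Sigma(S)$ is not heavy and $\PP(1\in\Sigma(S))=0$.
\end{corollary}
\pf Let $x_1$ be the largest point of $S$ below $t$. On $[0,t)$ the set $\Sigma(S)$ coincides with $x_1K$, for $K$ as in Example 1. So Theorem \ref{sets} applies on every such interval. For a self-similar set, the probability of containing $1$ equals the probability of containing an independent uniform point of $[0,1]$, which is the expected measure of the set in $[0,1]$. Apply this to $\Sigma(S)$ and to its boundary.
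\endpf

\noindent{\bf Remark.} Absolute continuity of the errors is essential to our argument, which says nothing about the deterministic sequences $x_k=\lambda^k$. We also make no claim that the H\"older exponent $1/q$ is optimal.

\section{The Ewens family}

\subsection{Poisson--Dirichlet frequencies}

The Poisson--Dirichlet sequence $P=(P_1,P_2,\ldots)$ with parameter $\theta$ is obtained by ranking and normalising the points of a Poisson process with intensity $\theta e^{-x}dx/x$ on $(0,\infty)$; see \cite{kingman}.

\begin{corollary}\label{PD}
If $\theta>1/\log2$, the Bernoulli convolution of $P$ a.s.\ has a H\"older continuous density. If $\theta\le1/\log2$, the set $\Sigma(P)$ is a.s.\ null.
\end{corollary}
\pf On $(0,1)$, adding an independent Poisson process with intensity $\theta(1-e^{-x})dx/x$ produces the process of Example 2. The added process is empty with positive probability. So the almost sure conclusions of Theorems \ref{main} and \ref{sets} hold for the original points in $(0,1)$. Adjoining the finitely many other points and rescaling preserves both assertions.
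\endpf

\subsection{Case $\theta\le1/\log2$}

The compositions ${\cal C}_n$ can be realised so that their ranked parts, divided by $n$, converge a.s.\ to $P$; see \cite{kingman,GP}. By Scheff\'e's lemma the convergence holds in $\ell^1$, so $n^{-1}\Sigma({\cal C}_n)\to\Sigma(P)$ in the Hausdorff metric. The limit is a compact null set by Corollary \ref{PD}. It contains no interval, hence $\Lambda_n/n\to0$. This is the second assertion of Theorem \ref{ewens}.

\subsection{Case $\theta>1/\log2$}

For $N\le n/2$, the numbers of parts of ${\cal C}_n$ of sizes $k=1,\ldots,N$ are within $O(N/n)$ in total variation of independent Poisson variables with means $\theta/k$, by \cite{ABT}. Take for $N$ a power of $2$ which is a small fraction of $n$. It is then enough to prove the following statement about this Poisson multiset: for each $\varepsilon>0$ there is $c>0$ such that, for large $N$, its subset sums contain a run of length $cN$ with probability at least $1-3\varepsilon$.

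Choose an integer $M$ and $0<\varepsilon_0<1$ with $(1-1/M)(\theta\log2-\varepsilon_0)\ge1$. For $1\le i\le\log_2N$, call $(N2^{-i},N2^{1-i}]$ the $i$th {\em band}, and let $b_i$ be the number of parts in the first $i$ bands. This is a Poisson variable with mean within $\theta$ of $i\theta\log2$. By Chernoff's bound there is $C_1$, not depending on $N$, such that with probability at least $1-\varepsilon$
\begin{equation}\label{counts}
|b_i-i\theta\log2|\le\varepsilon_0i+C_1\quad\mbox{for all }i.
\end{equation}
Condition on counts satisfying (\ref{counts}). The parts can then be listed band by band as independent variables $T_1,T_2,\ldots$, each with probabilities proportional to $1/k$ on its band. Put $\rho_j=N2^{-i}$ when $T_j$ is in band $i$. Write ${\rm e}(t)=e^{2\pi it}$, and $\|t\|$ for the distance from $t$ to $\ZZ$. Summation by parts gives
\begin{equation}\label{abel}
|\EE\,{\rm e}(tT_j)|\le\frac1{\rho_j\|t\|}.
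\end{equation}

Let $g$ be the mass function of the Bernoulli convolution of the parts. Its Fourier transform on $\TT=\RR/\ZZ$ is $\hat g(\xi)=\prod_j(1+{\rm e}(\xi T_j))/2$. Fix an even $q\ge4$ with
\begin{equation}\label{qchoice}
4^{\theta+1}(2/\sqrt q)^{1/(2M)}\le2^{-4},
\end{equation}
and put $Q=q!$. For $R=2^i$, let $g_R$ be the function on $\ZZ$ whose transform is the restriction of $\hat g$ to
$$E_R=\{\xi\in\TT:\ R/N<\dist(\xi,Q^{-1}\ZZ)\le2R/N\}.$$
This set has measure at most $2QR/N$, and is empty unless $R<N$.

\begin{lemma}\label{torus}
Conditionally on counts satisfying {\rm (\ref{counts})}, we have $\EE\|Ng_R\|_\infty^q\le CR^{-2}$ for all $R\ge q$, where $C$ depends only on $\theta,M,q,C_1$.
\end{lemma}
\pf We adapt the proof of Proposition \ref{moment}. By Young's inequality, in bounding $\|g_R\|_q$ we may keep only the first $b_i$ parts. Let $J_1$ consist of the $j\le b_i$ not divisible by $M$, and $J_2$ of the multiples of $M$ up to $b_{\lfloor i/2\rfloor}$. The expected $q$th power of the norm is an integral over the subgroup $\HH=\{\xi\in\TT^q:\sum\xi_l=0\}$, restricted to $E_R^q$. The $j$th factor of the integrand is
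$$\EE\prod_{l=1}^q\frac{1+{\rm e}(\xi_lT_j)}2=\EE\,{\rm e}(\langle\sigma_j,\xi\rangle T_j),$$
where $\sigma_j$ is uniform on $\{0,1\}^q$.

Let $j\in J_2$, so that $\rho_j\ge N/\sqrt R$. By H\"older's inequality the factor has modulus at most $\max_l\EE\cos^q(\pi\xi_lT_j)$. Expand this power by the binomial theorem. For $1\le h\le q/2$ we have $\|h\xi_l\|>R/N$, so (\ref{abel}) bounds the result by
$$2^{-q}\binom q{q/2}+R^{-1/2}\le2/\sqrt q.$$

For $j\in J_1$, (\ref{abel}) bounds the modulus by $\PP(\|\langle\sigma_j,\xi\rangle\|\le2^q/\rho_j)+\eta$, where $\eta=2^{-q}$. Define $\sigma'_j$ and scan $J_1$ as before, now accepting $j$ whenever $\sigma'_j\notin V$. Lemma \ref{odl} with $\delta=1/2$ gives (\ref{traj}) with $s_j=s=1/2$.

Complete ${\bf 1}$ and the $h$ accepted vectors to a basis of $\RR^q$ by adding $q-1-h$ coordinate vectors. The $q-1$ basis vectors other than ${\bf 1}$ define a surjective homomorphism from $\HH$ to $\TT^{q-1}$, which preserves Haar measure. So (\ref{vol}) holds with $R/N$ in place of $R$. As before, we conclude that
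$$\EE\|g_R\|_q^q\le C(b_i+1)^q\,4^{b_i}(2/\sqrt q)^{|J_2|}\,W^{q-1},$$
where $W$ is the largest of $(R/N)\Pi_{b_i+1}$ and the $\Pi_k/\rho_k$, $k\in J_1$.

By (\ref{counts}) and the choice of $M$, we have $\Pi_k\le C2^{-i'}$ when $T_k$ is in band $i'$, and $\Pi_{b_i+1}\le C2^{-i}$. Hence $W\le C/N$. Also $b_i\le(\theta+1)i+C$ and $|J_2|\ge i/(2M)-C$. So (\ref{qchoice}) gives $\EE\|g_R\|_q^q\le CN^{1-q}R^{-3}$.

Finally, the transform of $g_R^{q/2}$ is supported within distance $qR/N$ of $Q^{-1}\ZZ$. The Cauchy--Schwarz inequality and Parseval's identity give $\|g_R\|_\infty^q\le(2qQR/N)\|g_R\|_q^q$, and the lemma follows.
\endpf

We can now finish the proof of Theorem \ref{ewens}. By (\ref{counts}) the sum of all parts is at most a constant times $N$. So there are a constant $c_1>0$ and an integer $x_0$ with $g(x_0)\ge c_1/N$. By Lemma \ref{torus} and Markov's inequality, we can fix a power of two $R_0\ge q$, not depending on $N$, such that
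$$\sum_{R\ge R_0}\|g_R\|_\infty\le\frac{c_1}{8N}$$
with conditional probability at least $1-\varepsilon$.

The remaining frequencies lie within $R_0/N$ of $Q^{-1}\ZZ$. Consider first the arcs around the nonzero points of $Q^{-1}\ZZ/\ZZ$. For large $N$, each part which is at most $\sqrt N$ and congruent to $1$ modulo $Q$ contributes a factor at most $\cos(\pi/(2Q))$ to $|\hat g|$ on these arcs. Unconditionally, the number of such parts is Poisson with mean tending to infinity. The arcs have total length at most $2QR_0/N$. So for large $N$, with probability at least $1-\varepsilon$, they contribute at most $c_1/(8N)$ to $g$ at every point.

Let $g_0$ be the contribution of the last arc, $\|\xi\|\le R_0/N$. With probability at least $1-3\varepsilon$ we have
$$g(x_0)\ge\frac{c_1}N,\qquad\|g-g_0\|_\infty\le\frac{c_1}{4N},\qquad
|g_0(x+1)-g_0(x)|\le\frac{2\pi R_0^2}{N^2}\ \mbox{ for all }x.$$
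It follows that $g(x)>0$ whenever $|x-x_0|\le c_1N/(8\pi R_0^2)$. Every such integer $x$ is a subset sum, which gives the required run.
\endpf

\begin{thebibliography}{99}

\bibitem{arratia} R. Arratia, On the central role of scale invariant Poisson processes on $(0,\infty)$, in {\it Microsurveys in Discrete Probability}, DIMACS Series 41, Amer. Math. Soc., 1998.

\bibitem{ABT} R. Arratia, A. D. Barbour and S. Tavar\'e, Poisson process approximations for the Ewens sampling formula, {\it Ann. Appl. Probab.} 2 (1992).

\bibitem{BKTZ} S. Baker, H. Koivusalo, S. Troscheit and X. Zhang, On the Fourier transform of random Bernoulli convolutions, preprint, 2025.

\bibitem{BR} B. B\'ar\'any and M. Rams, Smoothness of random self-similar measures on the line and the existence of interior points, preprint, 2025.

\bibitem{BFJL} G. Brito, C. Fowler, M. Junge and A. Levy, Ewens sampling and invariable generation, {\it Combin. Probab. Comput.} 27 (2018).

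\bibitem{DSSS} M. Dekking, K. Simon, B. Sz\'ekely and N. Szekeres, The interior of randomly perturbed self-similar sets on the line, {\it Adv. Math.} 448 (2024).

\bibitem{FGK} K. Ford, B. Green and D. Koukoulopoulos, Equal sums in random sets and the concentration of divisors, {\it Invent. Math.} 232 (2023).

\bibitem{GSSY} D. Galicer, S. Saglietti, P. Shmerkin and A. Yavicoli, $L^q$ dimensions and projections of random measures, {\it Nonlinearity} 29 (2016).

\bibitem{GP} A. Gnedin and J. Pitman, Self-similar and Markov composition structures, {\it Zap. Nauchn. Sem. POMI} 326 (2005).

\bibitem{KKS} J. Kahn, J. Koml\'os and E. Szemer\'edi, On the probability that a random $\pm1$-matrix is singular, {\it J. Amer. Math. Soc.} 8 (1995).

\bibitem{kingman} J. F. C. Kingman, {\it Poisson Processes}, Oxford University Press, 1993.

\bibitem{odlyzko} A. M. Odlyzko, On subspaces spanned by random selections of $\pm1$ vectors, {\it J. Combin. Theory Ser. A} 47 (1988).

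\bibitem{PSS} Y. Peres, K. Simon and B. Solomyak, Absolute continuity for random iterated function systems with overlaps, {\it J. London Math. Soc.} 74 (2006).

\bibitem{rogozin} B. A. Rogozin, On the increase of dispersion of sums of independent random variables, {\it Theory Probab. Appl.} 6 (1961).

\bibitem{shmerkin} P. Shmerkin, On the exceptional set for absolute continuity of Bernoulli convolutions, {\it Geom. Funct. Anal.} 24 (2014).

\end{thebibliography}
\end{document}
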